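\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\be}{\mathbf e}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\TV}{TV}

\title{Strong convergence of vector-BGK models and of the Boltzmann equation\\ to BV solutions of the compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

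\begin{abstract}
We prove total variation bounds, uniform in time and in the relaxation parameter, for a general class of kinetic equations in one space dimension with data of small total variation. The class contains vector-BGK models with any finite number of velocities and the hard-sphere Boltzmann equation. As a consequence, the kinetic solutions converge strongly, on every time interval, to the Maxwellian of the unique small BV entropy solution of the compressible Euler equations. Nothing is assumed about the number of shocks or their interactions. The proof represents each hydrodynamic mode exactly by a random walk in space-time. All nonlinear errors are bounded by the local area spanned by the time and space derivatives of the solution, and this area is estimated by coupling two walks.
\end{abstract}

\section{Introduction}
We are concerned with kinetic approximations of a strictly hyperbolic system of $n$ conservation laws,
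\begin{equation}\label{CL}
\partial_t w+\partial_x A(w)=0,\qquad w(0,x)=w_0(x),\qquad (t,x)\in[0,+\infty)\times\R,
\end{equation}
where $w_0$ has small total variation. The main example is compressible gas dynamics. The first approximation that we consider is the vector-BGK model \cite{ADN,Bou}
\begin{equation}\label{BGK}
\partial_t f_l+v_l\,\partial_x f_l=\frac1\tau\big(M_l(w)-f_l\big),\qquad w=\sum_l f_l ,
\end{equation}
in which
\begin{itemize}
\item the finitely many unknowns $f_l$ take values in $\R^n$, and the velocities $v_l\in\R$ are not all equal;
\item the Maxwellians are smooth and satisfy $\sum_l M_l(w)=w$ and $\sum_l v_lM_l(w)=A(w)$;
\item $\tau>0$ is the relaxation time.
\end{itemize}
The second one is the equation that these models imitate, the hard-sphere Boltzmann equation for plane waves with Knudsen number $\tau$:
\begin{equation}\label{Boltz}
\partial_t f+v_1\partial_x f=\frac1\tau\,\mathcal Q(f,f),\qquad v\in\R^3 .
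\end{equation}
We ask whether their solutions converge, as $\tau\to0$, to the entropy solution of \eqref{CL} after shocks have formed and started to interact.

When the limit is smooth the theory is well developed. We refer to \cite{Ni,Caf} for the Boltzmann equation and to \cite{BV,Tz} for the relative entropy method. Vector-BGK models under the diffusive scaling were proposed in \cite{CN} as approximations of the incompressible Navier--Stokes equations. Their convergence was proved locally in time in \cite{BN}, and on arbitrary time intervals by R.~Bianchini \cite{RB}, whose paper is our starting point. There too the limit is smooth, and the relative entropy estimate involves its Lipschitz norm. Under the hyperbolic scaling of the same model this norm in general blows up in finite time.

Much less is known in the presence of shocks. Convergence of relaxation approximations follows from monotonicity for scalar laws \cite{Nat}, and from compensated compactness for suitable $2\times2$ systems \cite{Se}. Bounds in BV were obtained for systems with a special geometry, as in \cite{BS}. For general systems, S.~Bianchini and Bressan \cite{BB05} proved BV bounds for the artificial viscosity approximation. The result closest to ours is the extension of their theory by S.~Bianchini \cite{SB} to the Jin--Xin model \cite{JX}, which is \eqref{BGK} with two velocities. More recently, Chen, Kang and Vasseur \cite{CKV} obtained small BV solutions of the barotropic Euler system as limits of Navier--Stokes solutions. For the Boltzmann equation, Yu \cite{Yu} treated piecewise smooth flows with non-interacting weak shocks. Riemann solutions were reached by Huang, Wang, Wang and Yang \cite{HWWY} and by Choe, Kang and Kim \cite{CKK}. In these works on \eqref{Boltz} the wave pattern of the limit is prescribed. As far as we know, general data of small total variation had not been treated for \eqref{Boltz}, nor for \eqref{BGK} with a general flux and more than two velocities.

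Our main result, Theorem \ref{main}, covers both equations. For Maxwellian data, smoothed at the scale $\tau$, we prove that the solution is global and that its total variation remains small, with a bound independent of $t$ and $\tau$. This holds for every strictly hyperbolic limit system. For gas dynamics, and more generally when \eqref{CL} has a convex entropy and genuinely nonlinear or linearly degenerate fields, the whole family converges to the Glimm--Bressan solution. The result is one-dimensional and perturbative, and it gives no rate of convergence.

Let us describe the strategy. From \cite{BB02,BB05} we borrow three ideas: the gradient is decomposed into scalar waves, the time derivative is estimated together with the space derivative, and interactions within one family are controlled by an area functional. Interactions between different families are controlled as in \cite{Gl}. The decomposition in \cite{BB05,SB} relies on a centre manifold of travelling waves and on scalar equations with a maximum principle. A general kinetic equation provides no such scalar equations, even after linearization, and we proceed differently.

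First, we show that every diffusive dispersion relation is satisfied \emph{exactly}, near the origin, by a random walk in space-time whose steps have exponential tails (Lemma \ref{ext}). This restores positivity. Second, we measure all interactions by a single density $\cI$, the area of the parallelogram spanned by $\partial_tF$ and $\partial_xF$ in a local $L^2$ space, where $F$ is the kinetic unknown. This density vanishes on travelling waves. We construct scalar waves that are transported by Markov chains up to sources of size $\cI$. Third, a coupling argument bounds the integral of $\cI$ by the square of the total source, which closes the estimate.

\subsection{Plan of the paper}
Section \ref{S2} describes the class of models, constructs the linear kernels and proves the interaction bound for Markov chains. Section \ref{S3} contains the main theorem, the nonlinear interaction estimate and the passage to the limit.

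\section{The class of models, formal limit, and auxiliary results}\label{S2}
Let $V\subset H\subset V'$ be real Hilbert spaces with dense continuous embeddings, and let $\langle\cdot,\cdot\rangle$ denote both the product of $H$ and the duality. We write the model, for the perturbation $F(t,x)\in V$ of a constant equilibrium, as
\begin{equation}\label{KE}
\partial_tF+\Lambda\partial_xF=\frac1\tau Q(F).
\end{equation}

\begin{hypothesis}\label{ass}
\begin{itemize}
\item[(A1)] $\Lambda:V\to V'$ is bounded and symmetric. The map $Q$ is smooth from a neighbourhood of $0\in V$ to $V'$, and $Q(0)=0$.
\item[(A2)] There is a subspace $E\subset V$ of dimension $n$, with $H$-orthogonal projection $\Pi$, such that $\Pi Q=0$. The operator $L=-Q'(0)$ is symmetric, and $\langle Lg,g\rangle\ge c\|g-\Pi g\|_V^2$ with $c>0$.
\item[(A3)] $\Pi\Lambda|_E$ has distinct eigenvalues $\bar\lambda_1,\dots,\bar\lambda_n$. Its orthonormal eigenvectors $\bar r_i$ satisfy $\psi_i:=(\Lambda-\bar\lambda_i)\bar r_i\neq0$.
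\item[(A4)] The map $w\mapsto\Lambda M(w)$, with $M$ defined below, is smooth with values in $V$.
\end{itemize}
\end{hypothesis}

The last part of (A3) is the Shizuta--Kawashima condition \cite{SK}: no eigenvector of $\Lambda$ lies in $E$. By (A2), $L$ is an isomorphism from $V\cap\ker\Pi$ onto $V'\cap\ker\Pi$. The inverse function theorem then gives, for small $w\in E\simeq\R^n$, a unique small $M(w)\in V$ with $Q(M(w))=0$ and $\Pi M(w)=w$. For $F$ small in $V$ it also gives
\begin{equation}\label{micro}
F-M(\Pi F)=-L^{-1}Q(F)+O\big(\|F\|_V\|Q(F)\|_{V'}\big)\quad\text{in }V.
\end{equation}
The formal limit of \eqref{KE} is \eqref{CL} with $A(w)=\Pi\Lambda M(w)$. We denote by $\lambda_i(w)$ the eigenvalues of $A'(w)$, so that $\lambda_i(0)=\bar\lambda_i$.

\begin{remark}\label{examples}
Both models of the introduction satisfy Assumptions \ref{ass}.
\begin{itemize}
\item Consider \eqref{BGK} near a state $\bar w$ where $A'$ has distinct eigenvalues. Assume the stability condition of \cite{Bou} at this state: for some positive definite symmetric matrix $\Sigma$,
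\begin{equation}\label{sub}
\text{all the matrices } \Sigma M_l'(\bar w)\text{ are symmetric and positive definite.}
\end{equation}
Take $F=(f_l-M_l(\bar w))_l$ and $V=H$, with $\langle f,g\rangle=\sum_l\Sigma M_l'(\bar w)^{-1}f_l\cdot g_l$. Then $\Pi f=(M_l'(\bar w)\sum_kf_k)_l$ is an orthogonal projection and $L=1-\Pi$. A nonzero element of $E$ has all its components $f_l$ nonzero, so it is not an eigenvector of $\Lambda=\mathrm{diag}(v_l)$.
\item In \eqref{Boltz}, put $f=\mathsf M+\mathsf M^{1/2}F$, where $\mathsf M$ is the standard Gaussian. Let $H$ consist of the functions in $L^2(\R^3)$ that are invariant under rotations about the $v_1$ axis. Let $\|g\|_V^2=\int(1+|v|)g^2\,dv$ and $\Lambda=v_1$. Then $Q(F)=-LF+\Gamma(F,F)$, and $E$ is spanned by $\mathsf M^{1/2}$, $v_1\mathsf M^{1/2}$, $|v|^2\mathsf M^{1/2}$. The boundedness and the coercivity (A2) of $L$ are classical \cite{Gr}, and so is the boundedness of $\Gamma:V\times V\to V'$ \cite{GPS}. The speeds $\bar\lambda_i$ are $0,\pm\sqrt{5/3}$, the operator $\Lambda$ has no eigenvectors, and (A4) follows from the Gaussian decay of the Maxwellians.
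\end{itemize}
\end{remark}

Fix a mollifier $\varrho\ge0$ in $C_c^\infty(-1,1)$ and let $\varrho_\tau=\tau^{-1}\varrho(\cdot/\tau)$. We take the initial data
\begin{equation}\label{data}
F(0,\cdot)=M(\varrho_\tau*w_0),\qquad \delta_0:=\|w_0\|_{L^\infty}+\TV(w_0).
\end{equation}
The dilation $(t,x)\mapsto(t,x)/\tau$ does not change $\delta_0$, so we set $\tau=1$ until the passage to the limit.

It is convenient to define $F$ for $t\le0$ too. We put $F=F(0)-t\chi(t)\Lambda\partial_xF(0)$ there, with $\chi$ smooth, $\chi=1$ near $0$ and $\chi=0$ for $t\le-1$. The problem becomes
\begin{equation}\label{KG}
\partial_tF+\Lambda\partial_xF=Q(F)+G,\qquad G=0\ \text{ for } t\ge0 .
\end{equation}
The forcing $G$ is continuous across $t=0$. We write $\nabla=(\partial_t,\partial_x)$. By (A4), for $t<0$,
\begin{equation}\label{past}
\|\nabla F\|_V+\|F_{tx}\|_V+\|G\|_{V'}+\|\nabla G\|_{V'}+\|G_{tx}\|_{V'}\le C\,|dw_0|([x-1,x+1]).
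\end{equation}

\subsection{Preliminary results}
Points of the plane are written $X=(t,x)$ and $Y=(t_Y,x_Y)$, with $|X|=|t|+|x|$. From now on convolutions are in space-time, and $\hat K(s,\zeta)=\int e^{-st-\zeta x}K\,dt\,dx$. For a small constant state $a\in E$ we set
\[
\cL_a=\partial_t+\Lambda\partial_x-Q'(M(a)),\qquad \hat\cL_a=s+\zeta\Lambda-Q'(M(a)),\qquad
\Omega_\alpha=\{\re s>-\alpha,\ |\re\zeta|<\alpha\}.
\]
We use the following consequence of the Plancherel and Paley--Wiener theorems. A bounded holomorphic operator-valued function on $\{\re s>s_0,\ |\re\zeta|<\alpha\}$ defines a causal operator that commutes with translations. This operator is bounded for the norm $\|e^{-s_1t-\kappa|x-x_0|}\,\cdot\,\|_{L^2}$ whenever $s_1>s_0$ and $0\le\kappa<\alpha$. By causality the same holds on each half-plane $\{t\le T\}$.

The next lemma is the usual spectral analysis of a linearized kinetic equation; compare \cite{EP}.

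\begin{lemma}\label{symbol}
For every $r>0$ there is $\alpha>0$ such that $\hat\cL_a^{-1}:V'\to V$ is holomorphic and uniformly bounded on $\Omega_\alpha\cap\{|s|+|\zeta|>r\}$ for $|a|\le\alpha$. Near the origin,
\begin{equation}\label{poles}
\hat\cL_a^{-1}=\sum_{i=1}^n\frac{r_i(\zeta)\otimes\ell_i(\zeta)}{s-\mu_i(\zeta)}+\text{a holomorphic function},\qquad
\mu_i(\zeta)=-\lambda_i(a)\zeta+b_i(a)\zeta^2+O(\zeta^3).
\end{equation}
Here $\mu_i$, the vectors $r_i\in V$ and the functionals $\ell_i$ on $V'$ are holomorphic in $\zeta$, real for real $\zeta$, and smooth in $a$. Moreover $\ell_ir_j=\delta_{ij}$, $r_i=\bar r_i$ at $(a,\zeta)=(0,0)$, and $b_i(0)=\langle L^{-1}\psi_i,\psi_i\rangle>0$.
\end{lemma}
\begin{proof}
Let $\re s\ge0$, $\xi\in\R$, $|s|+|\xi|\ge r/2$ and $(s+i\xi\Lambda+L)g=h$. Put $g^\perp=g-\Pi g$. By (A2), $c\|g^\perp\|_V^2\le\|h\|_{V'}\|g\|_V$. By (A3), homogeneity and compactness,
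\[
c(|s|+|\xi|)\,|\Pi g|\le\|(s+i\xi\Lambda)\Pi g\|_{V'}\le\|h\|_{V'}+C(1+|s|+|\xi|)\|g^\perp\|_V .
\]
Hence $\|g\|_V\le C_r\|h\|_{V'}$. The adjoint has the same form, so the operator is invertible. Small changes of $s,\zeta,a$ are small perturbations in the norm of operators $V\to V'$, and the first claim follows.

The operators $Q'(M(a))-\zeta\Lambda$ form a holomorphic family in $V'$ with domain $V$. For $\zeta=0$, zero is an isolated semisimple eigenvalue with projection $M'(a)\Pi$. For small $\zeta$, the part of the operator in the corresponding spectral subspace is $\zeta$ times a holomorphic $n\times n$ matrix, equal to $-A'(a)$ at $\zeta=0$. The eigenvalues of this matrix are simple. Analytic perturbation theory \cite{Kato} gives \eqref{poles}, and the second-order formula gives $b_i(0)$.
\end{proof}

Let $\tn F_T$ be the supremum, over all unit squares in $\{t\le T\}$, of the $L^2$ norm of $(F,F_t,F_x,F_{tx})$ with values in $V$. On a square this is the norm of $H^1_tH^1_x$. It controls $F$ in $L^\infty$, $F_t$ in $L^2_tL^\infty_x$ and $F_x$ in $L^\infty_tL^2_x$, so the usual product and composition estimates hold.

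\begin{lemma}\label{local}
Let $F$ solve \eqref{KG} for $t\le T$, where $T\ge0$, with $\tn F_T+\delta_0$ small. Then $F$ extends to a solution for $t\le T+1$, and $\tn F_{T+1}\le C(\tn F_T+\delta_0)$. Moreover $\nabla F\in L^2((-1,T+1)\times\R;V)$.
\end{lemma}
\begin{proof}
By Lemma \ref{symbol}, $\cL_0^{-1}$ is causal and bounded with the weights $e^{-t-\kappa|x-x_0|}$, for small $\kappa\ge0$. On sources supported in $\{t\ge T-1\}$ it is therefore bounded for $\tn\cdot_{T+1}$, from $V'$-valued to $V$-valued functions. Let $\tilde Q(F)=Q(F)+LF$, which vanishes to second order at $0$. Take a smooth $\chi(t)$ equal to $0$ for $t\le T-1$ and to $1$ for $t\ge T-\frac12$. The map
\[
Z\longmapsto\cL_0^{-1}\big[\chi'F+\chi G+\chi\tilde Q\big(Z+(1-\chi)F\big)\big]
\]
is a contraction on a ball of radius $C(\tn F_T+\delta_0)$. For $t\le T$ its fixed point equals $\chi F$, by uniqueness. Thus $Z+(1-\chi)F$ is the extension.

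Next, $\cL_0\nabla F=\tilde Q'(F)\nabla F+\nabla G$. Cut off $\nabla F$ smoothly for $t\le-1$, apply the weighted bound, absorb the small term, and let $\kappa\to0$. By \eqref{past} this proves the last claim.
\end{proof}

\subsection{Positive kernels for the hydrodynamic modes}
Let $\cS$ be the class of smooth kernels supported in $\{t\ge0\}$ such that, for some $\alpha>0$, all their derivatives are $O(e^{-\alpha|X|})$. Equivalently, $\hat K$ is holomorphic and rapidly decreasing in some $\Omega_\alpha$. A \emph{germ} is a function holomorphic near the origin and real for real arguments. Germs and kernels may be Hilbert space valued. When kernels depend on parameters, smooth dependence includes the same exponential bounds for the derivatives in the parameters.

\begin{lemma}\label{ext}
Let $\mu(\zeta)=-\lambda\zeta+b\zeta^2+O(\zeta^3)$ be a germ with $b>0$. For every germ $\phi$ there is $K\in\cS$, supported in $\{t>1\}$, such that
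\[
\hat K(\mu(\zeta),\zeta)=\phi(\zeta)\quad\text{near }\zeta=0 .
\]
If $\phi$ is scalar and $\phi(0)>0$, then one can take $K\ge0$, with $K>0$ on a square of side $8$. If $\mu$ and $\phi$ depend smoothly on a parameter in a compact set, so does $K$.
\end{lemma}
\begin{proof}
Fix $B\in C_c^\infty(\{t>1\})$ with $B\ge0$, $\int B=1$, and $B>0$ on a square of side $10$. It suffices to represent the germ $\phi(\zeta)/\hat B(\mu(\zeta),\zeta)$ by a measure on $\{t\ge0\}$ with an exponential moment, and then to convolve this measure with $B$. We call the new germ $\phi$ again.

In the coordinates $(bh^2t,\,h(x-\lambda t))$ the two germs become $(\mu(h\zeta)+\lambda h\zeta)/(bh^2)$ and $\phi(h\zeta)$. We may thus assume that $\mu=\zeta^2+O(h)$ and $\phi=\phi(0)+O(h)$ for $|\zeta|\le6$, with $h$ as small as we wish. For $|\zeta|\le5$ define holomorphic functions $\beta_\pm$ and $D_\pm$ by
\[
\beta_\pm(\zeta)^2=\mu(\zeta)-\mu(\pm1)-\mu'(\pm1)(\zeta\mp1),\qquad
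\beta_\pm=(1\mp\zeta)(1+O(h)),\qquad D_\pm=e^{1\mp\zeta-\beta_\pm}=1+O(h).
\]
On the curve $s=\mu(\zeta)$, the function $e^{\mp\zeta-t\beta_\pm(\zeta)^2}$ is the transform of the mass $e^{-t\beta_\pm(0)^2}\le e^{-t/2}$ placed at the point $(t,\pm1-\mu'(\pm1)t)$. Hence we only need bounded densities $k_\pm$, positive in the scalar case with $\phi(0)>0$, such that
\begin{equation}\label{rays}
\phi(\zeta)=\sum_\pm e^{1\mp\zeta}\int_0^\infty k_\pm(t)e^{-t\beta_\pm(\zeta)^2}dt .
\end{equation}
We use the first passage law of Brownian motion:
\[
e^{-c\beta}=\int_0^\infty\mathsf h_c(t)e^{-t\beta^2}dt,\qquad \mathsf h_c(t)=\frac{c\,e^{-c^2/4t}}{2\sqrt\pi\,t^{3/2}},\qquad |\arg c|,\ |\arg\beta|<\frac\pi4 .
\]
It shows that $k_\pm=\frac12\phi(0)\mathsf h_1$ represents $\frac12\phi(0)(D_++D_-)=\phi+O(h)$.

To remove the error, let $\gamma_+$ and $\gamma_-$ be the right and left halves of the circle $|z|=3$. For $\psi$ bounded and holomorphic in $\{|z|<4\}$, and $|\zeta|<3$, put
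\[
\mathcal T\psi(\zeta)=\sum_\pm\frac1{2\pi i}\int_{\gamma_\pm}\frac{D_\pm(\zeta)}{D_\pm(z)}\,\frac{\beta_\pm'(z)}{\beta_\pm(z)-\beta_\pm(\zeta)}\,\psi(z)\,dz .
\]
Each kernel differs from $1/(z-\zeta)$ by a function that is holomorphic in $|\zeta|\le4$. This difference is $O(h)$ on $|\zeta|=4$, hence also inside. By Cauchy's formula, $\mathcal T=1+O(h)$ on $H^\infty(\{|z|<4\})$. We can therefore solve $\mathcal T\psi=\phi-\frac12\phi(0)(D_++D_-)$ with $\psi=O(h)$.

For $z\in\gamma_\pm$ the number $y=\beta_\pm(z)$ satisfies $|y|\ge1$ and $|\arg y|\ge7\pi/18$, since $\arctan3>7\pi/18$. On one of the two rays $\arg r=\pm\pi/6$ we thus have $\re(yr)\le-c|r|$. Integrating along that ray, we get for $\beta$ near $1$
\[
\frac{e^{-\beta}}{\beta-y}=\int e^{yr}e^{-(1+r)\beta}dr=\int_0^\infty\Big(\int e^{yr}\mathsf h_{1+r}(t)\,dr\Big)e^{-t\beta^2}dt .
\]
On these rays $\re\big((1+r)^2\big)\ge1$, so $|\mathsf h_{1+r}|\le(1+|r|)\mathsf h_1$. It follows that \eqref{rays} holds with $k_\pm=(\frac12\phi(0)+O(h))\mathsf h_1$. We may replace $k_\pm$ by its real part, because the germs are real. For small $h$ this gives the positivity. Finally, $h$ can be chosen uniformly in the parameter, and differentiating in the parameter produces only polynomial factors in $t,r$ and derivatives of $B$.
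\end{proof}

Let $\mathcal C_j$ be the germ of the curve $s=\mu_j(\zeta)$. A kernel $K\in\cS$ with values in $V'$ is called \emph{null} at the state $a$ if $\hat Kr_j=0$ on $\mathcal C_j$ for every $j$.

\begin{lemma}\label{kernels}
The following objects exist for small $a$ and depend smoothly on $a$ and on any further parameters.
\begin{itemize}
\item[(a)] Probability densities $p_i\in\cS$, supported in $\{t>1\}$ and positive on a square of side $8$, with $\hat p_i=1$ on $\mathcal C_i$. In particular $\int xp_i=\lambda_i(a)\int tp_i$.
\item[(b)] For each scalar germ $\phi$, a kernel $K_i[\phi]\in\cS$ whose transform equals $\phi(\zeta)\ell_i(\zeta)$ on all the curves $\mathcal C_j$. We put $\Phi_i=K_i[1]$.
\item[(c)] For each null kernel $K$, a kernel $K^\sharp\in\cS$ with $K*Z=K^\sharp*\cL_aZ$.
\item[(d)] Kernels $\Psi_i\in\cS$ with values in $V$, and a multiplier $\mathcal R:V'\to V$, bounded and holomorphic on some $\Omega_\alpha$, such that
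\begin{equation}\label{recon}
Z=\sum_i\Psi_i*\Phi_i*Z+\mathcal R\,\cL_aZ .
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
(a) Apply Lemma \ref{ext} with $\phi=1$. The formula for the mean follows by differentiation at $\zeta=0$.

(b) Put $\phi_0(s,\zeta)=\phi(\zeta)\ell_i(\zeta)$. Given $\phi_{j-1}$, choose $k_j\in\cS$ with $\hat k_j=\phi_{j-1}$ on $\mathcal C_j$, and let $\phi_j=(\phi_{j-1}-\hat k_j)/(1-\hat p_j)$. This is a germ, because $\partial_s\hat p_j(0)\ne0$. The transform of the required kernel is $\sum_j\hat k_j\prod_{m<j}(1-\hat p_m)$.

(c) By \eqref{poles}, $\hat K\hat\cL_a^{-1}$ is holomorphic near the origin. By Lemma \ref{symbol} it is holomorphic and rapidly decreasing in some $\Omega_\alpha$.

(d) Choose $\Psi_i$ with $\hat\Psi_i=r_i$ on $\mathcal C_i$. Then $1-\sum_i\hat\Psi_i\hat\Phi_i$ annihilates $r_j$ on $\mathcal C_j$. We take $\mathcal R=(1-\sum_i\hat\Psi_i\hat\Phi_i)\hat\cL_a^{-1}$ and argue as in (c).
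\end{proof}

The identities in (c) and (d) extend, by truncation and causality, to the weighted spaces on half-planes used below. We add a subscript $a$ when the state has to be displayed.

For a unit vector $\be\in\R^2$ we write $\partial_\be=\be\cdot\nabla$. We denote by $\be^\perp$ its rotation by $\pi/2$, and by $\times$ the determinant of two vectors of $\R^2$. Let $\bar\be_i$ be the unit vector along $(1,\bar\lambda_i)$. For $\be$ away from $\pm\bar\be_i$ and $a$ small, set
\[
K_{i,\be}=K_i\Big[\frac{\be^\perp\cdot(\mu_i(\zeta),\zeta)}{\be\cdot(\mu_i(\zeta),\zeta)}\Big],\qquad
K_i^*=K_i\Big[\frac{\zeta\,(\mu_i(\zeta),\zeta)}{\mu_i(\zeta)+\lambda_i(a)\zeta}\Big],
\]
the second definition being read componentwise. The quotients are germs by \eqref{poles}, and $K_{i,-\be}=K_{i,\be}$. By construction, the following kernels are null:
\begin{equation}\label{null}
K_i[\phi]-p_i*K_i[\phi],\qquad \partial_{\be^\perp}\Phi_i-\partial_\be K_{i,\be},\qquad \nabla\partial_x\Phi_i-(\partial_t+\lambda_i(a)\partial_x)K_i^* .
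\end{equation}

\subsection{Counting the interactions}
The next lemma plays the role of the Glimm potential \cite{Gl} when $i\ne j$, and of the area functional of \cite{BB02} when $i=j$. The cancellation of paths that meet goes back to \cite{KM}.

\begin{lemma}\label{markov}
Given $\alpha,\kappa'>0$, there are $\delta',C>0$ with the following property. Let $\tilde p_i(Y,X)$ be measurable probability densities in $X$, vanishing unless $t_X>t_Y+1$, with
\[
|\tilde p_i(Y,X)-p_{i,0}(X-Y)|\le\delta'e^{-\alpha|X-Y|}.
\]
Let $\tilde P_iz(X)=\int\tilde p_i(Y,X)z(Y)\,dY$. Let $S_i\in L^1(\{t>0\};\R^2)$, $\|S\|=\sum_i\|S_i\|_{L^1}$ and $\omega_i=\sum_{m\ge0}\tilde P_i^mS_i$. Then
\[
\sup_m\int_{m<t\le m+1}|\omega_i|\le\|S\|,\qquad
\sum_{i,j}\iint e^{-\kappa'|Y-Y'|/2}\,|\omega_i(Y)\times\omega_j(Y')|\,dY\,dY'\le C\|S\|^2 .
\]
\end{lemma}
\begin{proof}
Consider the Markov chain with transition density $\tilde p_i$. For an integer $m\ge0$, let $\mathsf H^i_m(Y)$ be the law of the first point with time $>m$ of the chain started at $Y$. This point is $Y$ itself if $t_Y>m$. Put $\pi^i_m=\int\mathsf H^i_m(Y)S_i(Y)\,dY$. Then $\|\pi^i_m\|\le\|S\|$, and $\pi^i_{m'}=\mathsf H^i_{m'}\pi^i_m$ for $m'\ge m$. On $\{t>m\}$ we have $\omega_i=\sum_{r\ge0}\tilde P_i^r\pi_m^i$. On the strip $\Sigma_m=\{m<t\le m+1\}$ this reduces to $\omega_i=\pi^i_m$, which proves the first bound.

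For the second bound we may assume $t_{Y'}\ge t_Y$, by symmetry. Let $Y\in\Sigma_m$, $t_{Y''}>m$ and $0<\gamma\le\kappa'/2$. Then
\[
\tfrac{\kappa'}2|Y-Y'|\ge\gamma|Y-Y''|+\tfrac{\kappa'}2(t_{Y'}-t_{Y''})-\gamma|x_{Y'}-x_{Y''}|-C .
\]
For one step $W$ of a chain, $\mathbb Ee^{\gamma|x_W|-\kappa't_W/2}\le e^{-\kappa'/2}(1+C\gamma)$. We fix $\gamma$ so that this is less than $1$. Summing over the steps of the chain started at $Y''$, we are left to prove
\begin{equation}\label{goal}
\sum_m\iint 1_{\Sigma_m}(Y)\,e^{-\gamma|Y-Y'|}\,|\pi^i_m\times\pi^j_m|(dY,dY')\le C\|S\|^2 .
\end{equation}

\emph{Different families.} Suppose $\bar\lambda_i>\bar\lambda_j$; in the opposite case change the sign of $y$ below. Put
\[
y=x_Y-x_{Y'}-\tfrac12(\bar\lambda_i+\bar\lambda_j)(t_Y-t_{Y'}),\qquad h(y)=\int_y^\infty\sech(\gamma_1y')\,dy' .
\]
By Lemma \ref{kernels}(a), a step of either chain increases $y$ in mean by at least a constant $2c>0$, if $\delta'$ is small. Since $|h''|\le\gamma_1|h'|$, Taylor's formula shows that this step decreases $h(y)$ in mean by at least $c\sech(\gamma_1y)\ge ce^{-\gamma|Y-Y'|}$, if $\gamma_1$ is small. In passing from $m$ to $m+1$, the points of $\Sigma_m$ make one step and the others stay fixed. So $\iint h\,d|\pi_m^i|\,d|\pi^j_m|$ decreases by at least $c$ times the $m$-th term of \eqref{goal}. As $h$ is positive and bounded, \eqref{goal} follows.

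\emph{The same family.} We drop the index $i=j$ and put $R=2/\gamma$. For a density with finite variance the central limit theorem holds in total variation \cite{Pr}. Hence there is $n_0$ such that the $n_0$-fold convolution of $p_{i,0}$ is within $1/8$ in $L^1$ of each of its translates by $|W|\le R$. If $\delta'$ is small, the law of the increment of the actual chain over $n_0$ steps is within $1/8$ of this convolution, whatever the starting point. Consequently there is an integer $R_1$ with the following property. For any two starting points and any $|W|\le R$, the two increments $\Delta,\Delta'$ over $n_0$ steps can be coupled so that $\Delta'=\Delta-W$ and $|\Delta|\le R_1$ with probability at least $1/2$.

Let $r\ge1$ be an integer, $Y\in\Sigma_m$ and $|Y-Y'|\le rR$. Use this coupling $r$ times with $W=(Y'-Y)/r$. With probability at least $2^{-r}$, the two chains reach a common point whose time is at most $m'=m+1+rR_1$. So $\mathsf H_{m'}(Y)$ and $\mathsf H_{m'}(Y')$ have a common part of mass $2^{-r}$, and
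\begin{equation}\label{overlap}
\tfrac12\big\|\mathsf H_{m'}(Y)\otimes\mathsf H_{m'}(Y')-\mathsf H_{m'}(Y')\otimes\mathsf H_{m'}(Y)\big\|\le1-4^{-r}.
\end{equation}
The measure $\pi_m\times\pi_m$ is antisymmetric. Therefore $\pi_{m'}\times\pi_{m'}$ is the integral against it of the half-difference in \eqref{overlap}, whose norm is at most $1$ for all pairs. Thus $\mathcal A_m=\|\pi_m\times\pi_m\|\le\|S\|^2$ is nonincreasing, and
\[
|\pi_m\times\pi_m|\big(\{Y\in\Sigma_m,\ |Y-Y'|\le rR\}\big)\le4^r(\mathcal A_m-\mathcal A_{m+1+rR_1}).
\]
The left side of \eqref{goal} is then at most $\sum_{r\ge1}e^{-2(r-1)}4^r(1+rR_1)\|S\|^2$, and this series converges.
\end{proof}

\section{Total variation estimate and hydrodynamic limit}\label{S3}
We can now state the theorem.

\begin{theorem}\label{main}
Under Assumptions \ref{ass} there are $\delta_*,C>0$ such that the following holds whenever $\delta_0\le\delta_*$.
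\begin{itemize}
\item[(i)] For every $\tau>0$, problem \eqref{KE}, \eqref{data} has a global solution $F^\tau$. For all $t,T\ge0$,
\begin{gather*}
\sup_x\|F^\tau(t,x)\|_V+\int_\R\big(\|\partial_xF^\tau(t,x)\|_H+\|\partial_tF^\tau(t,x)\|_H\big)dx\le C\delta_0,\\
\int_0^T\!\!\int_\R\|F^\tau-M(\Pi F^\tau)\|_V\,dx\,dt\le C\delta_0\,\tau(T+\tau).
\end{gather*}
\item[(ii)] Every sequence $\tau\to0$ has a subsequence along which $F^\tau\to M(w)$ in $C([0,T];L^1_{\rm loc}(\R;H))$ for all $T$. The limit $w$ is a weak solution of \eqref{CL}, with $\TV(w(t))\le C\delta_0$.
\item[(iii)] Suppose that \eqref{CL} has a smooth entropy pair $(\eta,q)$ with $\eta''(0)$ positive definite. Then, after decreasing $\delta_*$, every such limit satisfies $\partial_t\eta(w)+\partial_xq(w)\le0$. If in addition each field is genuinely nonlinear or linearly degenerate, then the whole family converges, and $w$ is the Glimm--Bressan semigroup solution of \eqref{CL}.
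\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
(a) Theorem \ref{main} applies to every vector-BGK model \eqref{BGK} for a strictly hyperbolic system, near a state where \eqref{sub} holds. In particular, consider the five-velocity model of \cite{RB} under the hyperbolic scaling, near such a state. Its plane-wave solutions with data \eqref{data}, in any direction, converge for all times to the BV entropy solution of the isentropic Euler equations.

(b) Let $(\rho_0,u_0,\vartheta_0)-(1,0,1)$ have supremum norm and total variation at most $\delta_0$, with $\delta_0$ small. Let $f^\tau(0)$ be the local Maxwellian whose mass, momentum and energy are those of $(\rho_0,u_0,\vartheta_0)$ convolved with $\varrho_\tau$. Then \eqref{Boltz} has a global solution $f^\tau\ge0$ with $\sup_{t\ge0}\iint|\partial_xf^\tau|\,dv\,dx\le C\delta_0$. As $\tau\to0$, for all $T,R>0$,
\[
f^\tau\longrightarrow\frac{\rho}{(2\pi\vartheta)^{3/2}}\exp\Big(-\frac{|v-(u,0,0)|^2}{2\vartheta}\Big)\quad\text{in }C\big([0,T];L^1([-R,R]\times\R^3)\big).
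\]
Here $(\rho,u,\vartheta)$ is the small BV entropy solution, with data $(\rho_0,u_0,\vartheta_0)$, of
\[
\rho_t+(\rho u)_x=0,\qquad(\rho u)_t+(\rho u^2+\rho\vartheta)_x=0,\qquad\big(\rho(u^2+3\vartheta)\big)_t+\big(\rho u(u^2+5\vartheta)\big)_x=0 .
\]
\end{corollary}

The proof rests on an interaction estimate, for which we need some notation. Given $\kappa>\kappa'>0$, set
\[
\|Z\|_X^2=\int_{t_Y\le t_X}e^{-2\kappa|X-Y|}\|Z(Y)\|^2\,dY,
\]
and define $\|Z\|'_X$ in the same way with $\kappa'$. Solutions are measured in $V$ and sources in $V'$. Put
\[
N(X)=\max_{\nu}\|\partial_\nu F\|_X,\qquad N'(X)=\max_\nu\|\partial_\nu F\|'_X,\qquad
\cI(X)=N'(X)\,\min_\nu\|\partial_\nu F\|'_X ,
\]
where $\nu$ ranges over Euclidean unit vectors. Thus $\cI(X)$ is the area spanned by $F_t$ and $F_x$ for the norm $\|\cdot\|'_X$. For an integer $T\ge0$ let
\[
\cW(T)=\sum_{m=1}^T\sum_{l\in\mathbb Z}\cI(m,l).
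\]

\begin{theorem}\label{key}
There are $\kappa>\kappa'>0$ and $\delta,C>0$, independent of the integer $T\ge1$, with the following property. If $F$ solves \eqref{KG} for $t\le T$, with $\tn F_T+\delta_0\le\delta$ and $\cW(T)<\infty$, then
\[
\max_{1\le m\le T}\sum_lN'(m,l)\le C\big(\delta_0+\cW(T)\big),\qquad \cW(T)\le C\big(\delta_0+\cW(T)\big)^2 .
\]
\end{theorem}

\begin{proof}
We first fix the order of the constants. Choose smooth even functions $\chi_i$ on the unit circle, with $\chi_i=0$ near $\pm\bar\be_i$ and $\chi_i=1$ near $\pm\bar\be_j$ for $j\ne i$. Let $\alpha$ be a common exponent for $B$, $p_i$, $\Phi_i$, $\Psi_i$, $\mathcal R$, $K_i^*$, for $K_{i,\be}$ with $\be\in\operatorname{supp}\chi_i$, and for the kernels $K^\sharp$ that they produce through \eqref{null}. Set $\kappa=\alpha/10$. A small $\sigma>0$ is chosen next. Then $\kappa'\le\kappa/2$ is taken below one tenth of the decay rates of $K_{i,\be}$ and of the associated $K^\sharp$, for $|\be\times\bar\be_i|\ge\sigma/2$. The constant $\delta$ is chosen last. We write $C_0$ for constants that do not depend on $\sigma,\kappa',\delta$. All other constants may depend on $\sigma$ and $\kappa'$, but not on $\delta$.

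\medskip\noindent\emph{Step 1. Local estimates.}
We have $N\le N'\le C\delta$. For $t_Y\le t_X$ we have $\|Z\|_Y\le e^{\kappa|X-Y|}\|Z\|_X$, which we use without further mention. Let $\be(X)$ be a unit vector that minimizes $\|\partial_\be F\|_X$, and put $d(X)=\|\partial_{\be(X)}F\|'_X$. The functions $\partial_\be F$ and $\partial_{\be^\perp}F$ are orthogonal for $\|\cdot\|_X$, and the second has norm $N$. Hence
\begin{equation}\label{angle}
N\,|\be\times\nu|\le\|\partial_\nu F\|_X\le d+N\,|\be\times\nu|,\qquad Nd\le\sqrt2\,\cI .
\end{equation}
For the last inequality, consider $\partial_{\be^\perp}F\otimes\partial_\be F-\partial_\be F\otimes\partial_{\be^\perp}F$. By orthogonality, its norm is at least $Nd$ if we use $\|\cdot\|_X$ in the first factor and $\|\cdot\|_X'$ in the second. It equals $\sqrt2\,\cI$ if we use $\|\cdot\|'_X$ in both.

The influence of the data is measured by
\[
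\cE(t,x)=e^{-\kappa't_+/2}\int e^{-\kappa'|x-y|/2}\,|dw_0|(y).
\]
It satisfies $\cE(Y)\le e^{\kappa'|X-Y|/2}\cE(X)$ and $\int_{t>0}\cE\le C\delta_0$. By \eqref{past}, the norms $\|\cdot\|_X'$ of $G$, $\nabla G$ and $1_{t\le0}\nabla F$ are at most $C\cE(X)$.

Define the local state $\mathsf a=B*\Pi F$, with $B$ from the proof of Lemma \ref{ext}. Fix $X$ and let $a=\mathsf a(X)$. For $t_Y\le t_X$ we have $|\mathsf a(Y)-a|\le Ce^{2\kappa|X-Y|}N(X)$. The Poincar\'e inequality for exponential weights gives $\|\Pi F-a\|_X\le CN$. Together with \eqref{micro} and \eqref{KG}, this yields $\|F-M(a)\|_X\le C(N+\cE)$. Moreover,
\[
\cL_a(F-M(a))=O(\|F-M(a)\|_V^2)+G,\qquad \cL_a\partial_\nu F=\big(Q'(F)-Q'(M(a))\big)\partial_\nu F+\partial_\nu G .
\]
Let $K$ be null at $a$. By Lemma \ref{kernels}(c) and the Cauchy--Schwarz and Young inequalities, at the point $X$,
\begin{gather}
|K*(F-M(a))|\le C(N^2+\cE),\qquad |K*\partial_\nu F|\le C(N\|\partial_\nu F\|_X+\cE),\label{quad}\\
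\|K*(F-M(a))\|_X\le C(\delta N+\cE),\qquad \|\cL_a\partial_\nu F\|_X\le C(\delta\|\partial_\nu F\|_X+\cE).\label{small}
\end{gather}
The last bound also holds for $\cL_0$. From \eqref{recon},
\begin{equation}\label{rec2}
\|Z\|_X\le C_0\sum_i\|\Phi_{i,a}*Z\|_X+C_0\|\cL_aZ\|_X .
\end{equation}
Estimates \eqref{small} and \eqref{rec2} hold with primed norms as well.

For a kernel that depends on the state, write $K\star Z(Y)=(K_{\mathsf a(Y)}*Z)(Y)$. Define the waves and their transition operators by
\[
\theta_i=\Phi_i\star\nabla F=(\theta_i^t,\theta_i^x)\in\R^2,\qquad P_iz(X)=\int p_{i,\mathsf a(Y)}(X-Y)\,z(Y)\,dY .
\]
If $K=\Phi_i$, or $K=K_{i,\be}$ with $\be\in\operatorname{supp}\chi_i$, then
\begin{equation}\label{freeze}
\big|(1-P_i)(K\star\partial_\nu F)\big|(X)\le C\big(N\|\partial_\nu F\|_X+\cE\big).
\end{equation}
Indeed, replacing $\mathsf a(Y)$ by $a$ costs at most $C\int_{t_Y\le t_X}e^{-\alpha|X-Y|}|\mathsf a(Y)-a|\,\|\partial_\nu F\|_Y\,dY$. What remains is the first null kernel of \eqref{null} applied to $\partial_\nu F$.

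\medskip\noindent\emph{Step 2. Classification of the cells.}
For $k=(m,l)\in\mathbb Z^2$ with $m\le T$, let $\varphi_k=1_{(m-1,m]}(t)\,(1-|x-l|)_+$. These functions form a partition of unity, and we call $\{\varphi_k>0\}$ the cell $k$. A subscript $k$ means evaluation at the point $k$. Put $J_k=\cI_k+\cE_k$. We say that $k$ is of \emph{type $i$} if
\[
\|\partial_{\bar\be_i}F\|_k<\sigma N_k\qquad\text{and}\qquad\cE_k\le N_k^2 .
\]
In that case $|\be_k\times\bar\be_i|<\sigma$ by \eqref{angle}. For small $\sigma$ the index $i$ is therefore unique, and $\chi_j(\be_k)=1-\delta_{ij}$. All other cells are of \emph{type $0$}. We claim that
\begin{align}
N_k^2&\le CJ_k&&\text{in type }0,\label{type0}\\
\|\nabla F-c_k(-\bar\lambda_i,1)\,\bar r_i\|_k&\le C_0\sigma N_k&&\text{in type }i,\label{typei}
\end{align}
for a number $c_k$ with $C_0^{-1}N_k\le|c_k|\le C_0N_k$.

Let $a=\mathsf a(k)$. In type $0$ the claim is clear if $N_k^2\le\cE_k$ or $d_k\ge\sigma N_k/2$. Otherwise, \eqref{angle} shows that $\be=\be_k$ satisfies $|\be\times\bar\be_j|\ge\sigma/2$ for all $j$. The second null kernel of \eqref{null} and \eqref{small} then give
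\[
\|\Phi_{j,a}*\partial_{\be^\perp}F\|'_k\le C(d_k+\delta N_k'+\cE_k).
\]
By \eqref{rec2}, $N_k'\le C(d_k+\cE_k)$. With \eqref{angle} this implies \eqref{type0}.

In type $i$, the right sides of \eqref{small} are at most $C\delta N_k\le\sigma N_k$. The second null kernel with $\be=\bar\be_i$ gives $\|\Phi_{j,a}*\nabla F\|_k\le C_0\sigma N_k$ for $j\ne i$. The third one gives $\|\nabla(\Phi_{i,a}*F_x)\|_k\le C_0\sigma N_k$. By the Poincar\'e inequality there is $c_k$, with $|c_k|\le C_0N_k$, such that $\|\Phi_{j,a}*F_x-c_k\delta_{ij}\|_k\le C_0\sigma N_k$ for all $j$. Apply \eqref{rec2} to $Z=F_x-c_kr_i(0)$. Since $\cL_ar_i(0)=0$, $\Phi_{j,a}*r_i(0)=\delta_{ij}$ and $r_i(0)=\bar r_i+O(\delta)$, we obtain \eqref{typei}. For small $\sigma$, the lower bound on $|c_k|$ follows from it.

\medskip\noindent\emph{Step 3. Removing the transversal sources.}
On a travelling wave of the family $j$, the waves $\theta_i$ with $i\ne j$ are quadratically small, but need not vanish. We subtract this contribution. Put
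\[
\Theta_i(\be,\cdot)=\chi_i(\be)\big[\Phi_i\star\partial_{\be^\perp}F-K_{i,\be}\star\partial_\be F\big]\be^\perp,\qquad
\omega_i=\theta_i-\sum_k\varphi_k\,\Theta_i(\be_k,\cdot).
\]
The function $\Theta_i$ is even in $\be$. The bracket is a null kernel applied to $F-M(a)$, and so is its derivative in $\be$. By \eqref{quad},
\begin{equation}\label{Theta}
|\Theta_i(\be,\cdot)|\le C(N^2+\cE),\qquad|\Theta_i(\be,\cdot)-\Theta_i(\be',\cdot)|\le C(N^2+\cE)\,|\be\times\be'| .
\end{equation}
Since $|\be^\perp\cdot\nu|=|\be\times\nu|$, \eqref{angle} gives, for every unit vector $\nu$,
\begin{equation}\label{close}
|\omega_i\cdot\nu-\Phi_{i,0}*\partial_\nu F|\le C(\delta\|\partial_\nu F\|_k+\cE_k)\quad\text{in the cell }k .
\end{equation}
If the time of $k'$ does not exceed that of $k$, then \eqref{angle} also gives
\begin{equation}\label{neigh}
N_{k'}\,|\be_{k'}\times\be_k|\le e^{\kappa|k-k'|}d_k .
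\end{equation}
By \eqref{Theta} and \eqref{neigh}, replacing $\be_{k'}$ by $\be_k$ in the cell $k'$ costs $Ce^{2\kappa|k-k'|}J_k$. Consequently,
\[
(1-P_i)\omega_i=(1-P_i)\big(\theta_i-\Theta_i(\be_k,\cdot)\big)+O(J_k)\quad\text{in the cell }k .
\]
In type $0$ the right side is $O(J_k)$, by \eqref{freeze}, \eqref{Theta} and \eqref{type0}. In type $j\notin\{0,i\}$ we have, with $\be=\be_k$,
\[
\theta_i-\Theta_i(\be,\cdot)=(\Phi_i\star\partial_\be F)\,\be+(K_{i,\be}\star\partial_\be F)\,\be^\perp,
\]
and \eqref{freeze} applies with $\nu=\be$. We conclude that, in the cell $k$,
\begin{equation}\label{res}
(1-P_i)\omega_i=\begin{cases}(1-P_i)\theta_i+O(J_k)&\text{if $k$ is of type $i$},\\ O(J_k)&\text{otherwise.}\end{cases}
\end{equation}

\medskip\noindent\emph{Step 4. The remaining source is a divergence.}
For $W\in\R^2$ let $z_W(Y)=p_{i,\mathsf a(Y)}(W)\,\theta_i(Y)$. Then
\[
(1-P_i)\theta_i(X)=\int\big[z_W(X)-z_W(X-W)\big]dW .
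\]
In $\partial_tz_W^x-\partial_xz_W^t$ the second derivatives of $F$ cancel, and only the derivatives of $\mathsf a$ contribute. What remains is a finite sum of terms $\xi(F_t)\xi'(F_x)-\xi(F_x)\xi'(F_t)$, where $\xi,\xi'$ are linear functionals bounded for $\|\cdot\|_Y$. So this curl is at most $Ce^{-\alpha|W|}$ times the area spanned by $F_t,F_x$ for $\|\cdot\|_Y$. Define
\[
g_i(X)=\int\!\!\int_0^1W\cdot z_W(X-rW)\,dr\,dW .
\]
Since $\partial_x(W\cdot z_W)=W\cdot\nabla z_W^x-t_W(\partial_tz_W^x-\partial_xz_W^t)$, we get
\begin{equation}\label{div}
\partial_xg_i=(1-P_i)\theta_i^x+O\big(N_k\|\partial_{\be_k}F\|_k\big)\quad\text{in the cell }k .
\end{equation}
If we replace $\mathsf a(X-rW)$ by $a=\mathsf a(X)$ in the definition of $g_i(X)$, the error is $O(N^2)$. The integral in $r$ can then be computed, and the result is $(\Phi_{i,a}-p_{i,a}*\Phi_{i,a})*(F-M(a))$. By \eqref{quad}, \eqref{freeze} and \eqref{div},
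\begin{equation}\label{gsize}
|g_i|+|\partial_xg_i|\le C(N_k^2+\cE_k)\quad\text{in the cell }k .
\end{equation}

Fix $i$. If $k$ is of type $i$, let $\mathbf n_k$ be the vector orthogonal to $\be_k$ whose $x$ component is $1$. Otherwise let $\mathbf n_k=0$. These vectors are bounded. By \eqref{freeze}, $\be_k\cdot(1-P_i)\theta_i=O(J_k)$ in the cell $k$. Hence \eqref{res} and \eqref{div} give $(1-P_i)\omega_i=\partial_xg_i\,\mathbf n_k+O(J_k)$ in every cell.

If two cells $k,k'$ overlap, then $|g_i|\,|\mathbf n_k-\mathbf n_{k'}|\le C(J_k+J_{k'})$ on their intersection. This follows from \eqref{gsize} and \eqref{type0} if one of them is of type $0$. Otherwise $|\mathbf n_k-\mathbf n_{k'}|\le C|\be_k\times\be_{k'}|$, and we use \eqref{neigh}. As $\sum_k\partial_x\varphi_k=0$, we obtain
\begin{equation}\label{res2}
(1-P_i)\omega_i=\sum_k\partial_x(\varphi_kg_i)\,\mathbf n_k+O(J),\qquad J:=\sum_kJ_k1_{\{\varphi_k>0\}} .
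\end{equation}

\medskip\noindent\emph{Step 5. Absorbing the divergence in the transition probabilities.}
By Lemma \ref{kernels}(a) there are a unit square $U$ and $c>0$ such that $p_{i,a}(X-Y)\ge c$ whenever $a$ is small, $X$ is in the cell $k$, and $Y\in U_k=k+U$. For $k$ of type $i$, put $\mathbf m_k=\int_{U_k}\omega_i$. By \eqref{close} and \eqref{typei},
\[
|\mathbf m_k^x-c_k|\le C_0\sigma N_k,\qquad|\mathbf m_k\cdot\be_k|\le C(d_k+\cE_k).
\]
For small $\sigma$ it follows that $|\mathbf m^x_k|\ge N_k/C_0$ and $\mathbf m_k/\mathbf m_k^x=\mathbf n_k+O((d_k+\cE_k)/N_k)$. Define
\[
\tilde p_i(Y,X)=p_{i,\mathsf a(Y)}(X-Y)+\sum_{k\text{ of type }i}1_{U_k}(Y)\,\frac{\partial_x(\varphi_kg_i)(X)}{\mathbf m_k^x},
\]
where we set $\mathsf a(Y)=0$ for $t_Y>T$. Each added term has zero integral in $X$. It is supported where the first term is at least $c$. It is $O(N_k)=O(\delta)$, by \eqref{gsize} and $\cE_k\le N_k^2$. At most two such terms are nonzero at any point. So for small $\delta$ the kernels $\tilde p_i$ satisfy the hypotheses of Lemma \ref{markov}. Moreover,
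\[
(\tilde P_i-P_i)\omega_i=\sum_{k\text{ of type }i}\partial_x(\varphi_kg_i)\,\frac{\mathbf m_k}{\mathbf m_k^x}=\sum_k\partial_x(\varphi_kg_i)\,\mathbf n_k+O(J).
\]
With \eqref{res2}, this proves that $\omega_i-\tilde P_i\omega_i=O(J)$ for $t\le T$.

For $t\le0$ we have $|\omega_i|\le C\cE$. Therefore $S_i=1_{0<t\le T}\big(\omega_i-\tilde P_i(1_{t>0}\,\omega_i)\big)$ satisfies
\begin{equation}\label{source}
\|S\|\le C\big(\delta_0+\cW(T)\big),
\end{equation}
and $\omega_i=\sum_m\tilde P_i^mS_i$ for $0<t\le T$. Both conclusions of Lemma \ref{markov} now hold for $\omega_i$ on this strip.

\medskip\noindent\emph{Step 6. From the waves to the solution.}
Fix a unit vector $\nu$ and let $y_k=\|\partial_\nu F\|_k$. Use \eqref{recon} with $a=0$, Minkowski's inequality for the convolutions with $\Psi_i$, \eqref{small} and \eqref{close}. This gives
\[
y_k\le C\sum_i\int_{0<t_Y\le t_k}e^{-\kappa|k-Y|}|\omega_i(Y)\cdot\nu|\,dY+C\delta\sum_{t_{k'}\le t_k}e^{-\kappa|k-k'|}y_{k'}+C\cE_k .
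\]
Multiply by $e^{-\kappa'|k_0-k|}$ and sum over the $k$ with $t_k\le t_{k_0}$. The sum is finite and $\kappa'\le\kappa/2$, so the second term is absorbed when $\delta$ is small. Up to a constant, the sum dominates $\|\partial_\nu F\|'_{k_0}$. Renaming $k_0$ as $k$, we have
\begin{equation}\label{back}
\|\partial_\nu F\|'_k\le C\sum_i\int|\omega_i\cdot\nu|\,d\varpi_k+C\cE_k,\qquad d\varpi_k=1_{0<t_Y\le t_k}\,e^{-\kappa'|k-Y|}\,dY .
\end{equation}
Let $\mathfrak n_k=\sum_i\int|\omega_i|\,d\varpi_k$ and $\mathfrak d_k=\min_\nu\sum_i\int|\omega_i\cdot\nu|\,d\varpi_k$. The first bound of Lemma \ref{markov} gives $\sum_l\mathfrak n_{(m,l)}\le C\|S\|$. With \eqref{back} and \eqref{source}, this proves the first inequality of the theorem.

Taking $\nu$ orthogonal to $\omega_i(Y)$ in the definition of $\mathfrak d_k$, we see that
\[
\mathfrak n_k\mathfrak d_k\le\sum_{i,j}\iint|\omega_i(Y)\times\omega_j(Y')|\,d\varpi_k(Y)\,d\varpi_k(Y') .
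\]
Since $\sum_ke^{-\kappa'|k-Y|-\kappa'|k-Y'|}\le Ce^{-\kappa'|Y-Y'|/2}$, the second bound of Lemma \ref{markov} gives $\sum_k\mathfrak n_k\mathfrak d_k\le C\|S\|^2$. By \eqref{back}, $\cI_k\le C(\mathfrak n_k+\cE_k)(\mathfrak d_k+\cE_k)$. Hence
\[
\cW(T)\le C\big(\|S\|^2+\delta_0\|S\|+\delta_0^2\big),
\]
and \eqref{source} completes the proof.
\end{proof}

We turn to the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Global bounds.} Let $\tau=1$. We show by induction on the integer $T\ge0$ that the solution exists for $t\le T$ and satisfies
\begin{equation}\label{ind}
\tn F_T\le C_1\delta_0,\qquad\cW(T)\le C_1\delta_0^2 .
\end{equation}
Here $C_1$ is large, $\delta_*$ is small depending on $C_1$, and the constants $C$ below do not depend on $C_1$. The case $T=0$ follows from \eqref{past}.

Assume \eqref{ind}. Lemma \ref{local} extends the solution with $\tn F_{T+1}\le CC_1\delta_0$. It also shows that $\cW(T+1)$ is finite, because $\cI\le(N')^2$. By the first inequality of Theorem \ref{key},
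\[
\cW(T+1)\le\cW(T)+\sum_lN'(T+1,l)^2\le C_1\delta_0^2+CC_1\delta_0\big(\delta_0+\cW(T+1)\big).
\]
Thus $\cW(T+1)\le\delta_0$, and Theorem \ref{key} now gives
\begin{equation}\label{final}
\cW(T+1)\le C\delta_0^2,\qquad\sum_lN'(m,l)\le C\delta_0\quad(1\le m\le T+1).
\end{equation}
Recall that $|\nabla\mathsf a|\le CN$. By \eqref{final}, $\mathsf a(t,x)-\mathsf a(0,x)\to0$ as $x\to-\infty$, and $\int|\partial_x\mathsf a|\,dx\le C\delta_0$. Hence $|\mathsf a|\le C\delta_0$. Step 1 of the previous proof yields $\|F\|_X+\|\nabla F\|_X\le C\delta_0$.

Finally, apply \eqref{rec2} with $a=0$ to $F_{tx}$. We have $\Phi_{i,0}*F_{tx}=\partial_t\Phi_{i,0}*F_x$ and
\[
\cL_0F_{tx}=\big(Q'(F)-Q'(0)\big)F_{tx}+Q''(F)(F_t,F_x)+G_{tx}.
\]
We obtain $\tn F_{T+1}\le C\delta_0+C(C_1\delta_0)^2$, which closes the induction.

For $Z=\partial_\nu F$, the local energy estimate for the symmetric system $\cL_0$ gives
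\[
\sup_{m-1\le t\le m}\|Z(t)\|_{L^2((l,l+1);H)}\le C\big(\|Z\|_{(m,l)}+\|\cL_0Z\|_{(m,l)}\big)\le C(N+\cE)(m,l).
\]
Summing over $l$ proves the first estimate in (i). By \eqref{micro}, $\|F-M(\Pi F)\|_V\le C\|\nabla F\|_V$ for $t>0$, so \eqref{final} proves the second one. The statement for general $\tau$ follows by dilation.

\medskip
\emph{Compactness.} By (i) and Helly's theorem, a subsequence of $w^\tau=\Pi F^\tau$ converges in $C([0,T];L^1_{\rm loc})$ to some $w$. The limit is Lipschitz in time for the $L^1$ distance, and $w(0)=w_0$. The function $F^\tau-M(w^\tau)$ tends to zero in $L^1_{t,x}H$ and is uniformly Lipschitz in time in $L^1_xH$. So it tends to zero in $L^1_xH$ uniformly on $[0,T]$. Since
\[
\partial_tw^\tau+\partial_x\big(A(w^\tau)+\mathsf j^\tau\big)=0,\qquad\mathsf j^\tau=\Pi\Lambda\big(F^\tau-M(w^\tau)\big),
\]
part (ii) follows.

\medskip
\emph{Entropy inequality.} In the variables where $\tau=1$, and with $w=\Pi F$,
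\[
\partial_t\eta(w)+\partial_x\big(q(w)+\eta'(w)\mathsf j\big)=\mathcal D:=\eta''(w)(w_x,\mathsf j).
\]
For $k=(m,l)$ with $m\ge1$, let $\square_k=(m-1,m]\times[l,l+1)$. Then $\int_{\square_k}|\mathcal D|\le CN_k^2$. If $k$ is of type $i$, then \eqref{typei}, \eqref{KG} and \eqref{micro} show that, in $L^2(\square_k)$ and with errors at most $C_0\sigma|c_k|$,
\[
w_x\approx c_k\bar r_i,\qquad Q(F)\approx c_k\psi_i,\qquad\mathsf j\approx-c_k\Pi\Lambda L^{-1}\psi_i .
\]
The form $\eta''(0)$ is diagonal in the basis $(\bar r_j)$, because $\eta$ is an entropy and the speeds are distinct. Therefore
\[
\int_{\square_k}\mathcal D\le-c_k^2\big(b_i(0)\,\eta''(0)(\bar r_i,\bar r_i)-C_0\sigma\big)\le0,
\]
provided $\sigma$ was chosen small in terms of $\eta$. By \eqref{type0} and \eqref{final}, the sum of $N_k^2$ over all cells of type $0$ with $m\ge1$ is at most $C\delta_0$.

Let $\psi\ge0$ be a test function supported in $\{0<t<T\}$. In the original variables, the action of the entropy production on $\psi$ is
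\[
\tau\int\psi(\tau X)\,\mathcal D\,dX\le C\tau\sum_{k\text{ of type }0}N_k^2+C\tau^2\sum_{1\le m\le T/\tau+1}\sum_lN_{(m,l)}^2=O(\tau).
\]
The second sum accounts for the variation of $\psi(\tau X)$ on each square. Letting $\tau\to0$ gives the entropy inequality.

\medskip
\emph{Identification of the limit.} We use the following theorem of Bressan and Guerra \cite{BG}. Consider a strictly hyperbolic system with a strictly convex entropy, whose fields are genuinely nonlinear or linearly degenerate. Then every entropy weak solution that is $L^1$-Lipschitz in time, and takes values in the $L^1$ functions of sufficiently small total variation, is a trajectory of the standard semigroup. This proves (iii) when $w_0\in L^1$.

For general $w_0$, the semigroup solution is determined on each compact set by the data $w_01_{[-R,R]}$ with $R$ large. The same is true of the kinetic limit. Indeed, let $Z$ be the difference of the solutions with the full and the truncated data, in the variables where $\tau=1$. Then $\|\cL_0Z\|_{V'}\le C\delta_0\|Z\|_V$ for $t>0$. For $t\le0$, both $Z$ and the difference of the forcings vanish on $|x|\le R/\tau-2$. The weighted bound for $\cL_0^{-1}$ used in Lemma \ref{local} gives, for a fixed small $\kappa_1>0$,
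\[
\|e^{-t-\kappa_1|x|}Z\|_{L^2(\{t>0\};V)}\le Ce^{-\kappa_1R/\tau}.
\]
In the original variables, the two families therefore have the same limits in $\{t+\kappa_1|x|<\kappa_1R\}$. Every subsequential limit is thus the semigroup solution, and the whole family converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The assumptions were checked in Remark \ref{examples}. The model of \cite{RB} with $\varepsilon=1$ has velocities $(\pm\lambda,0)$, $(0,\pm\lambda)$, $(0,0)$ and Maxwellians $a_*w\pm A_j(w)/2\lambda$, $(1-4a_*)w$. Here $A_1,A_2$ are the isentropic Euler fluxes, and the weight $a_*$ is kept fixed as $\tau\to0$. Take for $\Sigma$ the Hessian of the energy. Then \eqref{sub} holds when $0<a_*<1/4$ and $2a_*\lambda$ exceeds the spectral radii of the matrices $A_j'(\bar w)$. For plane waves, both this Euler system and the one in (b) are strictly hyperbolic. Each has two genuinely nonlinear fields, one linearly degenerate field and a strictly convex entropy. So Theorem \ref{main}(iii) applies. In (b), the norm of $F$ in $H$ controls that of $f-\mathsf M$ in $L^1(dv)$.

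It remains to prove that $f\ge0$. Let $\tau=1$ and $g=\mathsf M^{-1/2}\max(-f,0)\le|F|$. Since $\|F\|_V$ is small, the collision frequency of $f$ is at least $c(1+|v|)$. Denote by $\Gamma_+$ the gain part of $\Gamma$. It is bounded from $V\times V$ to $V'$, because $\Gamma$ and its loss part are. From $|f|\le\mathsf M+\mathsf M^{1/2}|F|$ we get
\[
(\partial_t+v_1\partial_x)g+c(1+|v|)g\le\Gamma_+(\mathsf M^{1/2},g)+\Gamma_+(g,\mathsf M^{1/2})+\Gamma_+(|F|,g)+\Gamma_+(g,|F|).
\]
The first two terms on the right form Grad's gain operator, which is bounded on $L^2(\R^3)$ \cite{Gr}. Multiply by $e^{-\kappa_2|x|}g$, with $\kappa_2$ small, and integrate. The last two terms and the derivative of the weight are absorbed by $c\|g\|_V^2$. Gronwall's inequality and $g(0)=0$ give $g=0$.
\end{proof}

\end{document}
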